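\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=.95in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage{esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\newtheorem*{note*}{Note}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\OO}{\mathcal O}
\newcommand{\R}{\mathbb R}
\newcommand{\bb}{\mathbf b}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Scal}{\operatorname{Scal}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Energy and topology of $4$-manifolds with nonnegative Ricci curvature}
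\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove that, for a universal constant $C$, a complete noncompact $4$-manifold with $\Ric\ge0$ and square integrable traceless Ricci tensor $\Ric^\circ$ satisfies
$$
b_2(M)-C\le\frac1{8\pi^2}\int_M\bigl(|R|^2-|\Ric^\circ|^2\bigr)\le b_2(M)+C .
$$
Its curvature $R$ is therefore square integrable exactly when $b_2(M)$ is finite. This removes the Einstein equation from a theorem of Ozuch. We assume neither an upper bound on the Ricci curvature nor a lower bound on the volume, and the estimate localizes to unit balls with $\Ric\ge-3$. The proof cuts the manifold along weighted $\mu$-bubbles and uses their stability to bound both their curvature and their Betti numbers.
\end{abstract}

\maketitle

\section*{Introduction}
\renewcommand{\thetheorem}{\Alph{theorem}}

Let $(M,g)$ be a Riemannian four-manifold with curvature operator $R$ and traceless Ricci tensor $\Ric^\circ$. The \emph{energy} and the \emph{Einstein defect} of $U\subset M$ are
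\[
\E(U):=\frac1{8\pi^2}\int_U|R|^2\qquad\text{and}\qquad\D(U):=\frac1{8\pi^2}\int_U|\Ric^\circ|^2 .
\]
For closed $M$, the Chern-Gauss-Bonnet formula reads $\E(M)=\chi(M)+\D(M)$. On an open manifold there is also a contribution from infinity, which could a priori be infinite.

Ozuch \cite[Theorem A]{Ozu26} bounded this contribution for complete Ricci-flat metrics by proving that $b_2(M)-C\le\E(M)\le b_2(M)+C$. The noncollapsed case goes back to \cite{BKN89,Nak90,CN15}. Li and Zhang \cite{LZ26} have since classified the asymptotic cones of Ricci-flat four-manifolds of finite energy and shown that these manifolds have finite topological type. In the collapsed case, both works depend on the pointwise curvature bounds that Cheeger and Tian \cite{CT06} derive from the Einstein equation.

We show that the relation between energy and topology needs only a lower bound on the Ricci curvature.

\begin{theorem}\label{thm:main}
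There is a universal $C>0$ such that every complete noncompact four-manifold $(M,g)$ with $\Ric\ge0$ satisfies
$$
b_2(M)+\D(M)-C\le\E(M)\le b_2(M)+\D(M)+C,
$$
where infinite values are allowed. If moreover $\E(M)<+\infty$ and $r^{-4}\Vol B_r(p)\to0$ as $r\to+\infty$, then the following holds for all large $r$.
\begin{enumerate}
\item If $d(x,p)=r$, then $\fint_{B_{r/4}(x)}|R|^2\le Cr^{-4}+C\fint_{B_{r/2}(x)}|\Ric^\circ|^2$.
\item Some compact smooth domain $B_r(p)\subset Z_r\subset B_{2r}(p)$ satisfies $b_0(\partial Z_r)+b_1(\partial Z_r)\le C$, $b_2(Z_r)\le b_2(M)+C$ and
$$\E(M)-\D(M)=\chi(Z_r)\in\mathbb Z .$$
\item If $M$ is oriented, with signature $\tau(M)$, then the eta invariants of $\partial Z_r$ have a limit $\eta_\infty$, and
$$3|\eta_\infty+\tau(M)|\le2\E(M)-\D(M)\le2b_2(M)+\D(M)+C .$$
\end{enumerate}
\end{theorem}

When $\Ric=0$, we recover the energy estimate of \cite{Ozu26}. In general no pointwise decay is available: the product of a circle with a convex hypersurface of $\R^4$ can have finite energy and unbounded curvature.

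\begin{remark*}
The hypothesis $\Ric\ge0$ cannot be relaxed to $\Ric\ge-3$. Indeed, a warped product of exponentially shrinking flat $2$-tori over a periodic surface of infinite genus has bounded curvature, finite volume and $b_2=+\infty$. We do not determine the best constant $C$. We expect that $\chi(Z_r)=\chi(M)$ in (2), but we do not prove this.
\end{remark*}

Theorem \ref{thm:main} follows by scaling from local estimates, which do hold under any lower Ricci bound.

\begin{theorem}\label{thm:local}
There is a universal $C>0$ such that the balls $B_r=B_r(p)$ of a complete four-manifold with $\Ric\ge-3$ have the following properties.
\begin{enumerate}
\item If $B_2$ embeds smoothly in a four-manifold $X$, then $\E(B_1)\le b_2(X)+\D(B_2)+C$.
\item $\rk\bigl(H_2(B_1)\to H_2(B_2)\bigr)+\D(B_1)\le\E(B_2)+C$.
\item If $\E(B_2)\le1-\eps$ for some $\eps>0$, then $\E(B_1)\le\D(B_2)+C\eps^{-4}\Vol B_1$.
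\end{enumerate}
\end{theorem}

For Einstein metrics of sufficiently small energy, (3) corresponds to the key estimate \cite[Theorem 1.26]{CT06}. The threshold $1$ is optimal, since the Taub-NUT metric has energy $1$ and collapses at large scales. The application to exotic structures in \cite{Ozu26} also extends.

\begin{corollary}\label{cor:exotic}
Uncountably many exotic $\R^4$ carry no complete metric with $\Ric\ge0$ and $\Ric^\circ\in L^2$.
\end{corollary}

\subsection*{Outline of the proof}

As in \cite{CT06,Ozu26}, we look for a hypersurface $\Sigma$ in an annulus $A$ whose Chern-Gauss-Bonnet term and Betti numbers are bounded in terms of $\E(A)^{3/4}$, and we iterate. Those papers construct $\Sigma$ at the curvature scale, where a ball carries a definite amount of energy. In our setting such a ball may carry arbitrarily little energy, so the energy no longer counts these balls.

We take instead for $\Sigma$ a weighted $\mu$-bubble \cite{Gro23,CL24}. The argument of Schoen, Simon and Yau \cite{SSY75} bounds $\int_\Sigma|\II|^4$ in terms of $\int_\Sigma|R|^2$, which handles the geometric term. For the topology, the energy controls the thick part of $\Sigma$, while the thin part is a graph manifold. Stability gives a spectral lower bound on the scalar curvature of $\Sigma$, as in \cite{SY79}. The Gauss-Bonnet formula on the bases of the Seifert pieces then bounds their complexity by the integral of the negative part of this lower bound, divided by the length of the fibers. Finally, we choose the weight so that this negative part is supported where the fibers are not too short.

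\begin{note*}
Homology has real coefficients. The manifold $M$ is connected and need not be orientable. The letters $c$ and $C$ denote positive constants, universal unless a dependence is indicated.
\end{note*}

\renewcommand{\thetheorem}{\thesection.\arabic{theorem}}
\section{Reduction to boundary terms}

For a compact smooth domain $Z\subset M$ with boundary $\Sigma$, put
\[
J(\Sigma):=\int_\Sigma\bigl(|R||\II|+|\II|^3\bigr)\qquad\text{and}\qquad\bb(\Sigma):=b_0(\hat\Sigma)+b_1(\hat\Sigma),
\]
where a hat denotes the orientation double cover. By Poincar\'e duality, $\bb(\Sigma)$ bounds every Betti number of $\hat\Sigma$ and of $\Sigma$. By the Chern-Gauss-Bonnet formula,
\begin{equation}\label{eq:cgb}
|\E(Z)-\D(Z)-\chi(Z)|\le CJ(\Sigma).
\end{equation}
If $M$ is complete with $\Ric\ge-3$, then Gromov's packing argument in the free abelian cover \cite[Chapter 5]{Gro99} gives
\begin{equation}\label{eq:gromov}
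\rk\bigl(H_1(B_6(p))\to H_1(M)\bigr)\le C .
\end{equation}

\begin{lemma}\label{lem:top}
Let $M$ be complete with $\Ric\ge-3$ and let $Z\subset B_2(p)$. Then $|\chi(Z)-b_2(Z)|\le C(1+\bb(\Sigma))$. If $Z$ embeds in a four-manifold $X$, then $b_2(Z)\le b_2(X)+\bb(\Sigma)$.
\end{lemma}

\begin{proof}
By Mayer-Vietoris, the kernel of $H_k(Z)\to H_k(X)$ lies in the image of $H_k(\Sigma)$. This proves the second claim. Applied to $\hat Z\subset\hat M$ and combined with \eqref{eq:gromov}, it also gives $b_1(\hat Z)\le C+\bb(\Sigma)$. By duality, $b_3(\hat Z)=\dim H^1(\hat Z,\hat\Sigma)\le b_0(\hat\Sigma)+b_1(\hat Z)$. Finally, $b_k(Z)\le b_k(\hat Z)$, and $b_4(Z)\le b_0(Z)\le1+b_0(\Sigma)$.
\end{proof}

\section{Bounding the topology of three-manifolds through scalar curvature}

In this section $(\Sigma,g)$ is a closed connected oriented three-manifold and $R$ is its own curvature. Balls are intrinsic, and $|\cdot|$ denotes volume or area. Given $c_0>0$, we say that $x$ is \emph{pinched at scale $t$} if $B_t(x)$ contains a compact smooth domain $\Omega$ with
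\begin{equation}\label{eq:pinched}
|\Omega|\ge c_0t^3\qquad\text{and}\qquad|\Omega|\ge\tfrac16|\partial\Omega|^{3/2}.
\end{equation}
This never happens in $\R^3$, where $|\Omega|\le(6\sqrt\pi)^{-1}|\partial\Omega|^{3/2}$.

\begin{proposition}\label{prop:three}
There are universal $c_0,C>0$ with the following property. Let $W\ge0$ be a continuous function on $\Sigma$, let $\beta>0$ and $\Theta\ge1$, and assume that
\begin{enumerate}
\item[(a)] $\int_\Sigma\bigl(2|\nabla\phi|^2+\frac12\Scal\phi^2+W\phi^2\bigr)\ge0$ for all Lipschitz $\phi$,
\item[(b)] no point of $\{W>0\}$ is pinched at a scale less than $\beta$,
\item[(c)] $|B_t(x)|\le\Theta t^3$ for all $x$ and $t$.
\end{enumerate}
Then
\[
b_1(\Sigma)\le3+\frac C\beta\int_\Sigma W+Cn,\qquad\text{where}\quad n:=\Theta\,|\Sigma|^{1/4}\Bigl(\int_\Sigma|R|^2\Bigr)^{3/4}.
\]
\end{proposition}

The proof is a quantitative form of the collapsing theory of \cite{CG90}, at the regularity considered in \cite{And97}. The Gauss-Bonnet formula on the quotient of an averaged metric is also used, for Ricci-flat ends, in \cite[Section 3]{LZ26}. We will fix universal constants $N,\delta,m_0,L,D,\eps$ in this order. Sobolev norms are taken after rescaling the region considered to unit size. Recall that $W^{2,2}\subset C^{0,1/2}$ in dimension three.

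\subsection{Flat limits}

Let $a(x)$ be the supremum of the $t>0$ such that
\[
t\int_{B_t(x)}|R|^2\le1\qquad\text{and}\qquad|B_\tau(y)|\ge\tau^3\ \text{ whenever }d(x,y)+\tau\le t .
\]
The function $a$ is positive, finite and $1$-Lipschitz. A lower bound on volume ratios and an $L^2$ bound on curvature give harmonic coordinates of definite size with $W^{2,2}$ control of the metric \cite[Theorem 5.4]{Pet97}. We thus have such coordinates on $B_{ca(x)}(x)$.

If $0<\kappa<1$ and the balls $B_{\kappa a(x_j)}(x_j)$ are disjoint, then
\begin{equation}\label{eq:count}
\sum_j\min\Bigl\{1,\ a(x_j)\int_{B_{a(x_j)/\kappa}(x_j)}|R|^2\Bigr\}\le C(\kappa)\,n .
\end{equation}
Indeed, at most $C(\kappa)|\Sigma|t^{-3}$ indices have $a(x_j)\in[t,2t)$, and by (c) the corresponding large balls overlap at most $C(\kappa)\Theta$ times. These indices contribute at most $C(\kappa)\Theta\min\{|\Sigma|t^{-3},t\int_\Sigma|R|^2\}$, and we sum over dyadic $t$.

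Call $x$ \emph{$\eps$-regular}, or simply \emph{regular}, if $a(x)\int_{B_{a(x)/\eps}(x)}|R|^2\le\eps$.

\begin{lemma}\label{lem:limit}
Let $x_i\in\Sigma_i$ be $\eps_i$-regular with $\eps_i\to0$, and rescale so that $a(x_i)=1$. A subsequence of $(\Sigma_i,x_i)$ converges strongly in $W^{2,2}_{\mathrm{loc}}$ to a complete oriented flat manifold $F\ne\R^3$.
\end{lemma}

\begin{proof}
For $t<T$, the volume comparison of \cite[Theorem 1.1]{PW97} reads
\[
\bigl(T^{-3}|B_T(y)|\bigr)^{1/4}\le\bigl(t^{-3}|B_t(y)|\bigr)^{1/4}+C\Bigl(T\int_{B_T(y)}|R|^2\Bigr)^{1/4}.
\]
Since $|B_1(x_i)|\ge1$, volume ratios, and hence harmonic radii, are bounded below at bounded distance from $x_i$. This gives a flat limit. The convergence is strong by elliptic regularity, because $\Ric\to0$ in $L^2_{\mathrm{loc}}$. If the limit were $\R^3$, the same inequality would give $a(x_i)\ge2$ for large $i$.
\end{proof}

A closed flat three-manifold has $b_1\le3$. We may therefore assume from now on that $\Sigma$ is not diffeomorphic to one, so that all limits $F$ are noncompact. Then $F$ is $T^2\times\R$, or the orientable flat line bundle over a Klein bottle, or $\R^3/\langle\gamma\rangle$ for a screw motion $\gamma$ \cite[Theorem 3.5.1]{Wol11}. Let $\rho$ be the linear coordinate in the first case, and the distance to a soul in the other two. Its regular level sets are flat tori.

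\subsection{Necks}

Let $N$ be large and $\delta\ll N^{-1}$. A \emph{neck of width $d$} is an embedding of $T\times[-10Nd,10Nd]$, where $T$ is a flat $2$-torus of diameter $d$, with the following property. On the universal cover, rescaled so that $d=1$, the induced metric is $\delta$-close to the product metric in $W^{2,2}$ on every unit ball. Write $z$ for the last coordinate. The \emph{central torus} $\{z=0\}$ divides the \emph{core} $\{|z|\le Nd\}$ into two \emph{half-cores}. On the core, $a$ is comparable to the systole $\sys T$.

\begin{lemma}\label{lem:graph}
In a neck of $F$, each torus $\{z=z_0\}$ with $|z_0|\le5Nd$ is a graph over a level torus of $\rho$, and $\frac12\le|\partial_\rho z|\le2$ on it. If $F$ has one end, these tori miss the soul.
\end{lemma}

\begin{proof}
The second derivatives of the developing map are $O(\delta)$ in $W^{1,2}$, so geodesics of length $Nd$ are $C^1$-close to straight lines in the neck coordinates. The tori have diameter at most $2d$. A minimizing ray starting on one of them therefore has $\frac12\le|\dot z|\le2$ up to time $Nd$, and never returns to it. This applies to the rays normal to the soul.

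If $F$ has one end, then $H_2(F)=0$, so the torus bounds a compact region. It cannot contain a point of the soul, since two opposite normal rays would escape on different sides. In all cases the torus is embedded and transverse to $\partial_\rho$, hence a graph.
\end{proof}

In $\R^3/\langle\gamma\rangle$, the torus $\{\rho=\rho_0\}$ has diameter $(\pi/m+o(1))\rho_0$ as $\rho_0\to+\infty$, where $m\le+\infty$ is the order of the rotational part of $\gamma$. So there is $m_0=m_0(N,\delta)$ such that every end of $F$ contains necks arbitrarily far out, even with $\delta/2$ in place of $\delta$, unless $F=\R^3/\langle\gamma\rangle$ with $m\le m_0$. We call these exceptions \emph{Seifert models}. In a Seifert model $\gamma^m$ is a translation, of length $\lambda$ say. The translations in its direction define a circle action, which is determined by the metric up to sign.

Let $L$ be large. A regular point $x$ is \emph{fibered} if a ball of radius $L\lambda$ in some Seifert model embeds in $\Sigma$, with its center sent to $x$, so that the two metrics are $L^{-1}$-close in $W^{2,2}$ when $\lambda$ is scaled to $1$. On the inner half of this ball, $a$ is comparable to $\lambda$, with constants depending only on $m_0$.

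Call a neck of $\Sigma$ \emph{admissible} if $d\le D\sys T$ and its central torus contains a $\sqrt\eps$-regular point. Choose a maximal family of admissible necks with disjoint cores. It is finite, and its central tori cut $\Sigma$ into compact \emph{pieces}. A piece is \emph{elementary} if it is a solid torus, $T^2\times[0,1]$, or the twisted interval bundle over the Klein bottle.

\begin{lemma}\label{lem:pieces}
Given $L$, for all sufficiently large $D$ and sufficiently small $\eps$, every regular point of a nonelementary piece is fibered.
\end{lemma}

\begin{proof}
Otherwise take counterexamples $x_i$ with $D_i\to+\infty$ and $\eps_i\to0$. Their limit $(F,x)$ is not a Seifert model. Consider chosen necks whose cores meet a fixed bounded set. Their systoles are bounded below, because the sequence does not collapse. Their widths are bounded above, for otherwise $F$ would be the quotient of $\R^3$ by a group of translations of rank at most one. They thus subconverge in $C^1$ to necks of $F$. By Lemma \ref{lem:graph}, their central tori are disjoint graphs for large $i$.

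In particular, the chosen cores meeting $P:=\{|\rho|\le|\rho(x)|+1\}$ stay in a bounded set. Beyond this set, each end of $F$ contains a neck which gives an admissible neck of $\Sigma_i$ for large $i$. By maximality its core meets a chosen core, and that core misses $P$. Hence $x_i$ is enclosed by chosen tori, and all chosen tori in the enclosed region are graphs. Every piece containing $x_i$ is then elementary, a contradiction.
\end{proof}

\subsection{An almost isometric circle action}

The next lemma measures the failure of the action to be isometric \emph{linearly} in the curvature. This is what makes the errors summable.

\begin{lemma}\label{lem:action}
For $L$ large and $\eps$ small, there are open sets $V_\alpha$ with bounded overlap, and fibered points $x_\alpha\in V_\alpha$, with the following properties.
\begin{enumerate}
\item The diameter of $V_\alpha$ and the values of $a$ on $V_\alpha$ are comparable to $a(x_\alpha)$. Every fibered point $x$ satisfies $B_{ca(x)}(x)\subset V_\alpha$ for some $\alpha$.
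\item The union $V$ of the $V_\alpha$ carries a vector field $\Xi$, defined up to sign. On each $V_\alpha$ it generates an effective action of $\R/\mathbb Z$ with stabilizers of order at most $m_0$, and $|\Xi|$ is comparable to $a$.
\item Each $V_\alpha$ has an invariant flat metric $g_\alpha$ with $\|g-g_\alpha\|_{W^{2,2}}\le C\eta_\alpha$, where $\eta_\alpha^2\le\eps$ and $\sum_\alpha\eta_\alpha^2\le Cn$.
\item For a universal $c_0$, every $x\in V$ is pinched at some scale at most $Ca(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof constants depend only on $m_0$. Choose fibered points $x_\alpha$ so that the balls $B_{\lambda_\alpha/2}(x_\alpha)$ form a maximal disjoint family. In the model of $x_\alpha$, let $U_\alpha$ be the tube of radius $200m_0\lambda_\alpha$ about the axis if $x_\alpha$ is within $100m_0\lambda_\alpha$ of it. Otherwise let $U_\alpha$ be the tube of radius $10\lambda_\alpha$ about the orbit of $x_\alpha$. In both cases $U_\alpha=(B^2\times\R)/\langle\gamma\rangle$, where $\gamma^m$ is a translation of length $\lambda_\alpha$ and $m\le m_0$ is the order of the rotational part of $\gamma$.

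Where two tubes meet, their lengths $\lambda$ and, up to sign, their model actions are arbitrarily close for $L$ large. Indeed, as $L\to+\infty$ both models converge to the same Seifert model. So the balls $B_{2\lambda_\alpha}(x_\alpha)$ cover the fibered points, and the tubes can be divided into $k\le C$ classes, each consisting of disjoint tubes. Put
\[
\eta_\alpha^2:=a(x_\alpha)\int_{B_{C_1a(x_\alpha)}(x_\alpha)}|R|^2,
\]
with $C_1$ so large that this ball contains every chain of $k+1$ tubes starting at $U_\alpha$. The bounds on $\eta_\alpha$ in (3) follow from regularity and \eqref{eq:count}. The concentric tube of radius $\lambda_\alpha$ in $U_\alpha$ has volume close to $\pi\lambda_\alpha^3/m$ and boundary area close to $2\pi\lambda_\alpha^2/m$. Since $\pi(2\pi)^{-3/2}>\frac16$, this proves (4).

\emph{Local actions.} Fix $\alpha$, scale $\lambda_\alpha$ to $1$, and let $\eta$ be the $L^2$ norm of $R$ on $U_\alpha$. We work on a smooth convex part of $B^2\times\R$ containing several periods, and allow ourselves to shrink the radius slightly. By \cite[Theorem 1.3]{Uhl82} there is a $g$-orthonormal coframe $(e^j)$ whose connection form is $O(\eta)$ in $W^{1,2}$. Then $de^j=O(\eta)$ in $W^{1,2}$. The Poincar\'e lemma in Sobolev spaces \cite{CM10} gives a map $y$ to $\R^3$ with $dy^j-e^j=O(\eta)$ in $W^{2,2}$. Thus
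\begin{equation}\label{eq:develop}
\|y^*g_{\R^3}-g\|_{W^{2,2}}\le C\eta .
\end{equation}
Two maps satisfying \eqref{eq:develop} differ by a Euclidean isometry up to $O(\eta)$ in $W^{3,2}$. This follows from $\partial_i\partial_jy=\Gamma_{ij}^l\partial_ly$, where $\Gamma$ denotes the Christoffel symbols of $y^*g_{\R^3}$. For the same reason we may take $y$ to be $O(L^{-1})$-close to the model coordinates.

It follows that $y\circ\gamma=S\circ y+O(\eta)$ for an isometry $S$ close to $\gamma$. Replace $y$ by $\sum_j(\zeta\circ\gamma^{-j})\,S^j\circ y\circ\gamma^{-j}$, where the translates of $\zeta$ form a partition of unity. Now $y\circ\gamma=S\circ y$, and \eqref{eq:develop} still holds. Since $S^m$ is close to a translation, $S^m=\exp\xi$ for a unique Euclidean Killing field $\xi$ with small rotational part. This logarithm depends smoothly on $S^m$, and by uniqueness $S$ preserves it. So $y^*\xi$ descends to a vector field $\Xi_\alpha$ on the tube. It is close to the model field, its flow has period $1$, and it is Killing for $g_\alpha:=y^*g_{\R^3}$.

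\emph{Gluing.} We treat the $k$ classes in turn, shrinking all radii by $\lambda_\alpha/k$ at each step. Suppose that the fields of the earlier classes agree up to sign, and let $U_\alpha$ belong to the next class. On the overlap, let $\Phi_\theta$ be the flow of the earlier field, with the sign making it close to $\Xi_\alpha$. Lift it to the universal cover of $U_\alpha$, where $\Phi_1=\gamma^m$, and set
\[
\bar y:=\int_0^1\exp(-\theta\xi_\alpha)\circ y_\alpha\circ\Phi_\theta\,d\theta .
\]
The integrand is $1$-periodic in $\theta$. Hence $\bar y\circ\Phi_\theta=\exp(\theta\xi_\alpha)\circ\bar y$, and also $\bar y\circ\gamma=S\circ\bar y$.

Near two periods of an orbit lying in an earlier tube $U_{\alpha'}$, we have $y_\alpha=I\circ y_{\alpha'}+O(\eta_\alpha)$ for an isometry $I$. Comparing deck transformations and taking logarithms gives $\xi_\alpha=\pm I_*\xi_{\alpha'}+O(\eta_\alpha)$. Therefore $\bar y=y_\alpha+O(\eta_\alpha)$ in $W^{3,2}$. Replace $y_\alpha$ by $\zeta\bar y+(1-\zeta)y_\alpha$, where now $\zeta$ is a cutoff equal to $1$ on the shrunken earlier tubes. Equivariance is preserved, \eqref{eq:develop} holds with $\eta_\alpha$, and the new $\Xi_\alpha$ agrees up to sign with the earlier fields. The error at the $j$th step involves only the curvature on chains of at most $j$ tubes, which justifies the use of $\eta_\alpha$.

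After $k$ steps, let $V_\alpha$ be the union of the orbits meeting $B_{3\lambda_\alpha}(x_\alpha)$.
\end{proof}

Let $\bar g$ be the average of $g$ along the flow of $\Xi$. Since $g_\alpha$ is invariant, $\|g-\bar g\|_{W^{2,2}(V_\alpha)}\le C\eta_\alpha$. The quotient $\OO$ of $(V,\bar g)$ is a surface with cone points. Let $K$ be its Gauss curvature. We identify invariant functions on $V$ with functions on $\OO$.

\begin{lemma}\label{lem:base}
Let $\psi\colon\OO\to[0,1]$ be compactly supported, with $|\nabla\psi|\le C/a$. Then
\[
\int_\OO\bigl(2|\nabla\psi|^2+K\psi^2\bigr)\ge-\frac C\beta\int_\Sigma W-Cn .
\]
\end{lemma}

\begin{proof}
Put $l:=|\Xi|_{\bar g}$ and $\phi:=\psi\,l^{-1/2}$. For a metric $g'$, let $Q(g'):=\int(2|\nabla\phi|_{g'}^2+\frac12\Scal_{g'}\phi^2)\,dv_{g'}$. By (b) and Lemma \ref{lem:action}, $l\ge c\beta$ on $V\cap\{W>0\}$. So (a) gives $Q(g)\ge-C\beta^{-1}\int W$.

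The differential of $Q$ at $\bar g$ is invariant under the action, so it vanishes on $g-\bar g$, which has average zero. Along the segment from $\bar g$ to $g$, the second derivative of $Q$ is at most $C\sum_\alpha\|g-\bar g\|^2_{W^{2,2}(V_\alpha)}$. Hence $Q(g)\le Q(\bar g)+Cn$.

Finally, write $\bar g=g_\OO+l^2\vartheta^2$ with $\vartheta(\Xi)=1$. Then $\frac12\Scal_{\bar g}=K-l^{-1}\Delta l-\frac14l^2|d\vartheta|^2$, and an integration by parts gives
\[
Q(\bar g)\le\int_\OO\bigl(2|\nabla\psi|^2+K\psi^2-\tfrac12\psi^2|\nabla\log l|^2\bigr).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:neckcut}
For $\eps$ small, there is an invariant smooth function $\psi_0\colon V\to[0,1]$ which vanishes near the central tori, equals $1$ outside the cores, and is bounded in each $W^{3,2}(V_\alpha)$. In each half-core contained in $V$, the levels $\{\psi_0=\tau\}$, $0<\tau<1$, are tori parallel to the central one. They project to circles $\sigma_\tau$ filling an annulus $\mathcal A\subset\OO$, and
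\begin{equation}\label{eq:neckcut}
\int_{\mathcal A}\bigl(8|\nabla\psi_0|^2+|K|\bigr)+\int_{\sigma_\tau}|k_g|\le\frac{C_*}N,
\end{equation}
where $k_g$ is the geodesic curvature and $C_*$ does not depend on $N,\delta,m_0,L,D$.
\end{lemma}

\begin{proof}
It suffices to construct $\psi_0$ along a subsequence of any sequence of admissible necks with $\eps\to0$ and the other constants fixed. By Lemma \ref{lem:limit} we may assume that they converge to a neck of some $F$. By Lemma \ref{lem:graph}, each limiting half-core contains a region $\{\rho_0\le\rho\le\rho_0+Nd/4\}$, on which $|\nabla^2\rho|\le(Nd)^{-1}$.

By \eqref{eq:develop}, the maps $y_\alpha$ subconverge in $W^{3,2}$ to developing maps of $F$. So $\Xi$ converges locally to the logarithm of a nontrivial deck transformation with small rotation angle. For each of the three types of $F$, such a field preserves $\rho$. The average $\bar\rho$ of $\rho$ along $\Xi$ therefore converges to $\rho$ in $W^{3,2}$. Let $\psi_0$ be a monotone function of $\bar\rho$ which passes from $0$ to $1$ inside the above region, with slope at most a numerical constant times $(Nd)^{-1}$.

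It remains to check \eqref{eq:neckcut} in the limit, where the constants are numerical. The level tori have area at most $Cd\sys T$. The orbits are not contractible, so they have length at least $c\sys T$. Thus $\sigma_\tau$ has length at most $Cd$, and $\mathcal A$ has area at most $CNd^2$. Moreover $|k_g|\le|\nabla^2\rho|$, and $|K|\le3|\nabla^2\rho|^2$ by O'Neill's formula.
\end{proof}

\subsection{Proof of Proposition \ref{prop:three}}

Fix $N\ge C_*$. Let $\Sigma_*$ be the union of the nonelementary pieces. Call a half-core in $\Sigma_*$ \emph{clean} if all its points are regular, and hence fibered. Let $Y$ be the union of the nonregular points and of the half-cores in $\Sigma_*$ that are not clean.

By \eqref{eq:count}, the nonregular points are covered by at most $Cn$ balls $B_{ca(x)}(x)$, for any fixed small $c$. Each such ball meets boundedly many cores, and each core is covered by boundedly many such balls. So $Y$ has a cover by at most $Cn$ such balls, with bounded overlap. Using the harmonic coordinates, a loop in $Y$ can be homotoped in $\Sigma$ into the graph joining the centers of intersecting balls. Hence
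\begin{equation}\label{eq:thick}
\rk\bigl(H_1(Y)\to H_1(\Sigma)\bigr)\le Cn .
\end{equation}

Averaging cutoffs of the $V_\alpha$ gives invariant functions $\zeta_\alpha$, bounded in $W^{3,2}$, such that $\psi_1:=1-\prod_\alpha(1-\zeta_\alpha)$ has compact support in $V$ and equals $1$ at all fibered points. Put $\psi:=\psi_0\psi_1$ on $\Sigma_*$ and $\psi:=0$ elsewhere. By Lemma \ref{lem:pieces}, a point of $\Sigma_*$ where $\psi<1$ lies in $Y$ or in a clean half-core. On the projection of $Y\cap V$ to $\OO$, the integral of $a^{-2}+|\nabla\psi|^2+|\nabla^2\psi|+|K|$ is at most $Cn$.

By the coarea formula, there is a regular value $\tau\in(\frac14,\frac12)$ such that the curves of $\{\psi=\tau\}\subset\OO$ outside the clean half-cores satisfy $\int(|k_g|+a^{-1})\le Cn$. Each curve contributes at least $c$ to this integral. Indeed, a short one bounds a small disc with at most one cone point, of order at most $m_0$, and the Gauss-Bonnet formula applies. So there are at most $Cn$ such curves.

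Let $\OO'$ be the union of the components of $\{\psi\ge\tau\}\subset\OO$ whose underlying surface has negative Euler characteristic, and let $-e$ be the sum of these characteristics. Then $\OO'$ has at most $3e$ boundary circles. Put $\psi':=(2\psi-1)_+$ on $\OO'$ and $\psi':=0$ elsewhere. Cone points only lower the orbifold Euler characteristic, so the Gauss-Bonnet formula and \eqref{eq:neckcut} give
\[
-2\pi e\ge\int_{\OO'}K+\int_{\partial\OO'}k_g\ge\int_\OO\bigl(2|\nabla\psi'|^2+K\psi'^2\bigr)-Cn-3e\,\frac{C_*}N .
\]
By Lemma \ref{lem:base} and the choice of $N$,
\begin{equation}\label{eq:euler}
e\le\frac C\beta\int_\Sigma W+Cn .
\end{equation}

Now cut $\Sigma$ into blocks along the central tori and the tori $\{\psi=\tau\}$. Call a block \emph{essential} if it lies over $\OO'$, or if it lies in $\Sigma_*\cap\{\psi\le\tau\}$ outside the clean half-cores, and hence in $Y$. The essential blocks have at most $C(n+e)$ boundary tori. By \eqref{eq:thick}, and since a Seifert block has $b_1$ at most one more than its base, they span a subspace of $H_1(\Sigma)$ of dimension at most $C(n+e)$.

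Every other block is elementary, or Seifert fibered over a surface of nonnegative Euler characteristic. If it is closed, then $b_1(\Sigma)\le3$. Otherwise it has one or two boundary tori, and each of them carries all of its real first homology. Such blocks assemble into chains with the same property. By Mayer-Vietoris, $b_1(\Sigma)\le3$ if there is no essential block, and $b_1(\Sigma)\le C(n+e)$ otherwise. We conclude with \eqref{eq:euler}. \qed

\section{Finding almost Euclidean balls}

We return to a complete four-manifold $M$ with $\Ric\ge-3$ and prepare hypothesis (b) of Proposition \ref{prop:three}. The constant $c_0$ is now fixed, and the letters $\delta$ and $\eps$ are free again. Call $B_t(x)$ \emph{$\delta$-Euclidean} if $\Vol B_t(x)>(1-\delta)\frac{\pi^2}2t^4$.

A \emph{$(k,\eps)$-splitting map} is a harmonic map $u\colon B_r(x)\to\R^k$ with $r\le\eps$, $|du|\le1+\eps$ and
\[
\fint_{B_r(x)}\Bigl(\sum_{i,j}|\langle\nabla u_i,\nabla u_j\rangle-\delta_{ij}|+r^2|\nabla^2u|^2\Bigr)\le\eps .
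\]
We then call $B_r(x)$ a $(k,\eps)$-splitting ball. As $\eps\to0$, the rescaled balls $B_{r/10}(x)$ subconverge to balls in products $\R^k\times Y$, and $u$ converges to the projection. Conversely, such maps exist along any blow-up sequence converging to such a product. See \cite{CC96} and \cite[Lemma 1.21]{CN15}.

The first lemma is proved by an induction on the splitting dimension, in the spirit of \cite{KW11}. It is related to the codimension one volume estimate of \cite{KZ26}.

\begin{lemma}\label{lem:good}
For each $\delta>0$ there is $c=c(\delta)>0$ with the following property. If $r\le1$, then a subset of $B_r(x)$ of volume at least $c\Vol B_r(x)$ consists of points $y$ such that $B_t(y)$ is $\delta$-Euclidean for all $t\le c\,r^{-3}\Vol B_r(x)$.
\end{lemma}

\begin{proof}
A \emph{$c$-refinement} of a ball $B$ of radius $r$ is a family of disjoint balls $B^j\subset B$, of radii $t_j$, with
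\[
\sum_j\Vol B^j\ge c\Vol B\qquad\text{and}\qquad t_j^{-3}\Vol B^j\ge c\,r^{-3}\Vol B .
\]
We claim that for $0\le k\le3$ and $\eps'>0$ there are $\eps,c>0$ such that every $(k,\eps)$-splitting ball $B=B_r(x)$ has a $c$-refinement by $(k+1,\eps')$-splitting balls.

By the maximal inequality, half of $B_{r/100}(x)$ consists of points $y$ such that $u$ is $(k,\sqrt\eps)$-splitting on $B_t(y)$ for all $t\le r/2$. For such $y$, put
\[
t(y):=\max\bigl\{d(y,y'):\ d(y,y')\le r/50,\ |u(y)-u(y')|\le\tfrac12d(y,y')\bigr\}.
\]
This is positive because $du$ has a kernel. The Vitali lemma gives disjoint balls $B^j=B_{t_j}(y_j)$, with $t_j=t(y_j)$, of total volume at least $c\Vol B$. For $i\ne j$ we have $d(y_i,y_j)\ge t_i+t_j>t_i$, so $|u(y_i)-u(y_j)|>\frac12(t_i+t_j)$. Comparing volumes in $\R^k$ gives
\[
\sum_j(t_j/r)^3\le\sum_j(t_j/r)^k\le C .
\]
Discarding the balls with $\Vol B^j<c'(t_j/r)^3\Vol B$, for $c'$ small, thus leaves a refinement.

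As $\eps\to0$, the rescaled balls $B_{2t_j}(y_j)$ subconverge to a ball in $\R^k\times Y$. By the definition of $t_j$, this ball contains a unit segment issuing from its center which is not parallel to $\R^k$. A tangent cone at the midpoint splits off $\R^{k+1}$, by the splitting theorem \cite{CC96}. By compactness, for $\eps$ small each $B^j$ contains a $(k+1,\eps')$-splitting ball of radius at least $c(\eps')t_j$. This proves the claim.

Any ball of radius $r\le1$ contains a $(0,\eps)$-splitting ball of radius $\eps r$. Applying the claim four times, with the parameters chosen in reverse order, we obtain a $c$-refinement of $B_r(x)$ by $(4,\eps')$-splitting balls. Their radii satisfy $t_j\ge c\,t_j^{-3}\Vol B^j\ge c\,r^{-3}\Vol B_r(x)$. For $\eps'$ small, volume convergence \cite{CC97} and the Bishop-Gromov inequality show that every ball of radius at most $t_j/100$ centered in $\frac1{100}B^j$ is $\delta$-Euclidean.
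\end{proof}

The second lemma is a weak version of the isoperimetric inequality on minimizing boundaries of Bombieri and Giusti \cite{BG72}.

\begin{lemma}\label{lem:nopinch}
For each $h_1>0$ there is $\delta>0$ with the following property. Let $|f|,|\nabla f|\le1$ and $|h|\le h_1$. Let $Z$ be a smooth domain which minimizes $\int_{\partial Z}e^f-\int_Zhe^f$ under perturbations in $B_{1/5}(x)$, where $x\in\Sigma=\partial Z$. If $B_{t_0}(x)$ is $\delta$-Euclidean and $t_0\le\delta$, then the lifts of $x$ to $\hat\Sigma$ are not pinched at any scale $t\le\delta t_0$.
\end{lemma}

\begin{proof}
Otherwise take counterexamples with $\delta\to0$, rescale so that $t=1$, and let $\Omega_i$ be as in \eqref{eq:pinched}. The manifolds converge to $\R^4$. Balls of any fixed radius are eventually orientable by the Reifenberg theorem of \cite{CC97}, so we may view $\Omega_i$ as a subset of $\Sigma_i$.

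The $Z_i$ minimize perimeter up to factors tending to $1$ on balls whose radii tend to infinity. By \cite[Section 3]{ABS19}, they subconverge in $L^1_{\mathrm{loc}}$ to a perimeter minimizer in $\R^4$, and their perimeter measures converge as well. The limit has nonzero perimeter because $|\Omega_i|\ge c_0$. It is therefore a half-space \cite{Sim68}, say $\{x_4<0\}$.

Take splitting maps $u=(u_1,\dots,u_4)$ on large balls, converging to the coordinates. By the Poincar\'e inequality we can orient these balls so that $\det du\to1$ in $L^1$. Put $\omega:=-du_1\wedge du_2\wedge du_3$, a form of comass at most $1+o(1)$. For a cutoff $\varphi\ge0$ on $\R^4$ with $\varphi(u)=1$ on $\Omega_i$, Stokes' theorem gives
\[
\int_{\Sigma_i}\varphi(u)\,\omega=\int_{Z_i}(\partial_4\varphi)(u)\det du\longrightarrow\int_{\{x_4=0\}}\varphi=\lim_i\int_{\Sigma_i}\varphi(u).
\]
Hence $\int_{\Omega_i}\omega\ge|\Omega_i|-o(1)$. On the other hand, the degree of $(u_1,u_2,u_3)|_{\Omega_i}$ is an integer-valued function on $\R^3$ of total variation at most $(1+o(1))|\partial\Omega_i|$. The Euclidean Sobolev inequality and \eqref{eq:pinched} give
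\[
\int_{\Omega_i}\omega\le\int_{\R^3}|\deg|^{3/2}\le\frac{1+o(1)}{6\sqrt\pi}\,|\partial\Omega_i|^{3/2}\le\frac{1+o(1)}{\sqrt\pi}\,|\Omega_i| .
\]
This contradicts $|\Omega_i|\ge c_0$.
\end{proof}

\section{Cutting along a weighted \texorpdfstring{$\mu$}{mu}-bubble}

\begin{proposition}\label{prop:cut}
Let $M$ be complete with $\Ric\ge-3$, let $1\le r<r+s\le2$, and put $A:=B_{r+s}(p)\setminus B_r(p)$ and $v_1:=\Vol B_1(p)$. There is a compact smooth domain $B_r(p)\subset Z\subset B_{r+s}(p)$ whose boundary $\Sigma$, possibly empty, satisfies
\begin{equation}\label{eq:cut}
J(\Sigma)\le Cs^{-4}v_1^{1/4}\bigl(v_1+\E(A)\bigr)^{3/4}\qquad\text{and}\qquad\bb(\Sigma)\le Cs^{-8}\bigl(1+\E(A)\bigr)^{3/4}.
\end{equation}
\end{proposition}

\begin{proof}
We work with the metric $s^{-2}g$, for which $A=B_{\ell+1}(p)\setminus B_\ell(p)$ with $\ell:=r/s\ge1$. Put $v:=\Vol B_\ell(p)\le Cs^{-4}v_1$ and $E:=v+\E(A)$. By the Bishop-Gromov inequality,
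\begin{equation}\label{eq:bg}
v\le C\ell^4,\qquad\Vol B_{\ell+3}(p)\le Cv,\qquad\Vol B_1(x)\ge cv\ell^{-4}\quad\text{for }x\in B_{\ell+2}(p).
\end{equation}

\emph{Step 1: the minimizers.} Let $h$ be a smooth function with values in $[-h_0-1,h_0]$ and $|\nabla h|\le Ch_0$, equal to $h_0$ on $B_{\ell+2/5}(p)$ and to $-h_0-1$ outside $B_{\ell+3/5}(p)$. Let $f$ be any smooth function with $|f|,|\nabla f|\le1$. For $t\in[0,1]$, let $Z_t$ minimize
\[
\mathcal F_t(Z):=\int_{\partial Z}e^f-\int_Z(h+t)e^f
\]
among sets of finite perimeter with $B_\ell(p)\subset Z\subset B_{\ell+1}(p)$.

Suppose that $d(x,p)\ge\ell+\frac45$, and put $\mu(\tau):=\Vol(Z_t\cap B_\tau(x))/\Vol B_{1/5}(x)$. Comparison with $Z_t\setminus B_\tau(x)$ gives, for almost every $\tau\le\frac15$,
\[
\frac{|\partial(Z_t\cap B_\tau(x))|}{\Vol B_{1/5}(x)}+h_0\,\mu(\tau)\le C\mu'(\tau).
\]
So $\mu(\frac1{10})\le e^{-ch_0}$. For $h_0$ large, the relative isoperimetric inequality then gives $\mu^{3/4}\le C\mu'$ on $(0,\frac1{10})$, which forces $\mu(\frac1{20})=0$. The same argument applies to the complement of $Z_t$ when $d(x,p)\le\ell+\frac15$. We fix such a universal $h_0$. Then $\Sigma_t:=\partial Z_t$ lies in $\{\ell+\frac15\le d(\cdot,p)\le\ell+\frac45\}$, and it is smooth by the regularity theory for minimizing boundaries.

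Removing a ball also shows that $|\Sigma_t\cap B_\tau(x)|\le C\tau^{-1}\Vol B_\tau(x)$ for $x\in\Sigma_t$ and $\tau\le\frac15$. With \eqref{eq:bg}, this gives
\begin{equation}\label{eq:area}
|\Sigma_t|\le Cv\qquad\text{and}\qquad|\Sigma_t\cap B_\tau(x)|\le C\ell^4\tau^3\quad\text{for all }\tau>0 .
\end{equation}

Let $\nu$ be the outer normal and $H$ the mean curvature of $\Sigma_t$. The first variation gives $H+\partial_\nu f-h=t$, so $|H|\le C$. Using $\nabla^2f(\nu,\nu)=\Delta_Mf-\Delta_\Sigma f-H\partial_\nu f$, the linearization of $H+\partial_\nu f-h$ in the direction $w\nu$ is
\[
\mathcal Lw=-\operatorname{div}_\Sigma(\nabla w+w\nabla^\Sigma f)-qw,\qquad q:=|\II|^2+\Ric(\nu,\nu)-\Delta_Mf+H\partial_\nu f+\partial_\nu h .
\]
Stability means that $\int e^fw\mathcal Lw\ge0$. With $\phi=e^{f/2}w$, it reads
\begin{equation}\label{eq:stable}
\int_{\Sigma_t}q\phi^2\le\int_{\Sigma_t}\bigl|\nabla\phi+\tfrac12\phi\nabla^\Sigma f\bigr|^2 .
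\end{equation}
The Gauss equation gives $2(|\II|^2+\Ric(\nu,\nu))=\Scal_M-\Scal_\Sigma+|\II|^2+H^2$. So, for a universal $C_2$ independent of $f$,
\begin{equation}\label{eq:spectral}
\int_{\Sigma_t}\Bigl(2|\nabla\phi|^2+\tfrac12\Scal_\Sigma\phi^2+(C_2+\Delta_Mf)\phi^2\Bigr)\ge0 .
\end{equation}

\emph{Step 2: the weight.} Take $\delta$ from Lemma \ref{lem:nopinch} with $h_1=h_0+1$. Let $P_\tau$ be the heat semigroup of $M$, and let $T\in(0,1]$. For $t_0:=c(T)v\ell^{-4}\le\delta$ with $c(T)$ small, consider the open set
\[
G:=\{y:\ B_{t_0}(y)\text{ is $\delta$-Euclidean}\}.
\]
By Lemma \ref{lem:good} and \eqref{eq:bg}, $G$ fills a fraction of $B_{\sqrt T}(x)$ that is bounded below independently of $T$ and of $x\in\overline A$. The heat kernel lower bound of \cite{LY86} then provides $\varphi\in C_c^\infty(G)$ with $0\le\varphi\le1$ and $P_T\varphi\ge c_2$ on $\overline A$, where $c_2>0$ is independent of $T$. Put
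\[
\Lambda:=C_2/c_2\qquad\text{and}\qquad f:=-\Lambda\int_0^TP_\tau\varphi\,d\tau .
\]
Since $|\nabla P_\tau\varphi|\le C\tau^{-1/2}$, we can fix a universal $T$ for which $|f|,|\nabla f|\le1$. We have $\Delta_Mf=\Lambda(\varphi-P_T\varphi)$, so
\begin{equation}\label{eq:weight}
C_2+\Delta_Mf\le\Lambda\varphi\ \text{ on }A,\qquad|\Delta_Mf|\le C,\qquad\int_A|\nabla^2f|^2\le Cv .
\end{equation}
The last bound is the Bochner formula, integrated against a cutoff. In particular, $q\ge|\II|^2-C$.

\emph{Step 3: the choice of $t$.} For $t<t'$ we have $Z_t\subset Z_{t'}$, because
\[
\mathcal F_t(Z_t\cap Z_{t'})+\mathcal F_{t'}(Z_t\cup Z_{t'})\le\mathcal F_t(Z_t)+\mathcal F_{t'}(Z_{t'})-(t'-t)\int_{Z_t\setminus Z_{t'}}e^f .
\]
Fix $t$, and let $Z_t^\sigma$ be bounded by the normal graph of $\sigma e^{-f}$ over $\Sigma_t$. Since $\mathcal L(e^{-f})=-qe^{-f}\le C$, this graph satisfies $H+\partial_\nu f-h\le t+C_3\sigma$ for small $\sigma\ge0$, with $C_3$ universal. It therefore cannot touch $\Sigma_{t'}$ from the inside while $C_3\sigma<t'-t$. Increasing $\sigma$ from $0$, we find that $Z_{t'}\supset Z_t^{(t'-t)/C_3}$ when $t'-t$ is small.

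Consequently, if $\Psi\ge0$ is continuous, the derivative of the monotone function $t\mapsto\int_{Z_t\cap A}\Psi$ is at least $c\int_{\Sigma_t}\Psi$ wherever it exists. So $\int_{\Sigma_t}\Psi\le C\int_A\Psi$ for some $t$. We choose $Z=Z_t$ and $\Sigma=\Sigma_t$ in this way for $\Psi=1+|R|^2+|\nabla^2f|^2$, and obtain
\begin{equation}\label{eq:slice}
\int_\Sigma\bigl(1+|R|^2+|\nabla^2f|^2\bigr)\le CE .
\end{equation}

\emph{Step 4: the second fundamental form.} We follow \cite{SSY75}, in an integrated form that involves no derivative of $R$. Put $P:=1+|\II|+|R|+|\nabla^2f|$. Then $|\nabla H|\le CP$, and by the Codazzi equation $\nabla\II$ is totally symmetric and traceless up to $O(P)$. The refined Kato inequality for such tensors has constant $\frac35$ in dimension three. So the traceless part $\II^\circ$ satisfies
\[
\bigl|\nabla|\II^\circ|\bigr|^2\le\tfrac23|\nabla\II|^2+CP^2 .
\]
Let $\kappa_i$ be the principal curvatures and $K_{ij}=\kappa_i\kappa_j+O(|R|)$ the corresponding sectional curvatures of $\Sigma$. Integrating by parts and commuting derivatives gives
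\[
\int_\Sigma|\nabla\II|^2\le\int_\Sigma\Bigl(CP^2-\sum_{i<j}K_{ij}(\kappa_i-\kappa_j)^2\Bigr)\le\int_\Sigma|\II|^4+C\int_\Sigma\bigl(P^2+|\II|^3+|R||\II|^2\bigr),
\]
since $\sum_{i<j}\kappa_i\kappa_j(\kappa_i-\kappa_j)^2=H\operatorname{tr}\II^3-|\II|^4$. Now \eqref{eq:stable} with $\phi=|\II^\circ|$ yields
\[
\int_\Sigma|\II|^4\le\tfrac{11}{10}\int_\Sigma\bigl|\nabla|\II^\circ|\bigr|^2+C\int_\Sigma P^2\le\tfrac34\int_\Sigma|\II|^4+C\int_\Sigma\bigl(P^2+|\II|^3+|R||\II|^2\bigr).
\]
By Young's inequality, \eqref{eq:slice} and the Gauss equation,
\begin{equation}\label{eq:L4}
\int_\Sigma\bigl(|\II|^4+|R_\Sigma|^2\bigr)\le CE .
\end{equation}
H\"older's inequality and \eqref{eq:area} now give $J(\Sigma)\le Cv^{1/4}E^{3/4}$, which implies the first bound in \eqref{eq:cut}.

\emph{Step 5: the Betti numbers.} Each component $U$ of $B_{\ell+1}(p)\setminus\Sigma$ has volume at least $cv\ell^{-4}$. Indeed, if $U$ leaves $\{\ell+\frac1{10}\le d(\cdot,p)\le\ell+\frac9{10}\}$, then it contains a ball of radius $\frac1{20}$. Otherwise we may add $U$ to $Z$ or remove it, and minimality gives $|\partial U|\le C\Vol U$. By the relative isoperimetric inequality, $U$ then fills a definite fraction of some unit ball.

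The graph dual to $\Sigma$ in $B_{\ell+1}(p)$ thus has at most $C\ell^4$ vertices. Its cycles are detected in $H_1(M)$ by intersection with the components of $\Sigma$, so its first Betti number is at most $C$ by \eqref{eq:gromov}. Counting edges gives $b_0(\Sigma)\le C\ell^4$.

We apply Proposition \ref{prop:three} to each component of $\hat\Sigma$, with $W=\Lambda\varphi$, $\beta=\delta t_0\ge cv\ell^{-4}$ and $\Theta=C\ell^4$. Hypothesis (a) holds on $\Sigma$ by \eqref{eq:spectral} and \eqref{eq:weight}, and it passes to $\hat\Sigma$ by lifting a positive first eigenfunction. Hypothesis (b) is Lemma \ref{lem:nopinch}, and (c) follows from \eqref{eq:area}. Summing over the components with H\"older's inequality, and using \eqref{eq:area} and \eqref{eq:L4}, we obtain
\[
\bb(\Sigma)\le C\ell^4+C\beta^{-1}v+C\ell^4v^{1/4}E^{3/4}\le C\ell^8\bigl(1+\E(A)\bigr)^{3/4}.\qedhere
\]
\end{proof}

\section{Proofs of the theorems}

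We use the dyadic iteration of \cite{CT06,Ozu26} in the following form.

\begin{lemma}\label{lem:iterate}
Let $\Gamma\ge1$, and let $y\colon[1,2]\to\R$ be nondecreasing with
\[
y(r)\le\Gamma s^{-8}\bigl(1+y(r+s)-y(r)\bigr)^{3/4}\qquad\text{whenever }1\le r<r+s\le2 .
\]
Then $y(1)\le C\Gamma^4$.
\end{lemma}

\begin{proof}
We may assume $y(1)\ge0$. The numbers $x_i:=2^{-32i}(1+y(2-2^{-i}))$ tend to zero and satisfy $x_i\le C\Gamma x_{i+1}^{3/4}$. The largest of them is therefore at most $(C\Gamma)^4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
By \eqref{eq:cgb}, Lemma \ref{lem:top} and $v_1\le C$, the domain of Proposition \ref{prop:cut} satisfies
\begin{equation}\label{eq:final}
|\E(Z)-\D(Z)-b_2(Z)|+\bb(\Sigma)\le Cs^{-8}\bigl(1+\E(A)\bigr)^{3/4}.
\end{equation}

(1) We have $b_2(Z)\le b_2(X)+\bb(\Sigma)$. So Lemma \ref{lem:iterate} applies to $y(r):=\E(B_r)-\D(B_2)-b_2(X)$ when $b_2(X)$ is finite.

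(2) The rank $k$ of $H_2(B_1)\to H_2(B_2)$ is at most $b_2(Z)$. Using \eqref{eq:final} in the annulus $B_{3-r}\setminus B_{3-r-s}$, we see that Lemma \ref{lem:iterate} applies to $y(r):=k+\D(B_1)-\E(B_{3-r})$.

(3) If $\chi(Z)\le0$, then \eqref{eq:cgb} gives $\E(Z)-\D(Z)\le CJ(\Sigma)$. If $\chi(Z)\ge1$, it gives $CJ(\Sigma)\ge\eps$, so that $\E(Z)\le1\le C\eps^{-1}J(\Sigma)$. By the first bound in \eqref{eq:cut}, Lemma \ref{lem:iterate} applies to $y(r):=(\E(B_r)-\D(B_2))/v_1$ with $\Gamma=C\eps^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply parts (1) and (2) of Theorem \ref{thm:local} to $r^{-2}g$, with $X=M$, and let $r\to+\infty$. The rank of $H_2(B_r)\to H_2(B_{2r})$ is at least that of $H_2(B_r)\to H_2(M)$, which increases to $b_2(M)$. This proves both energy bounds.

Assume now that $\E(M)<+\infty$, and let $Z_r$ be given by Proposition \ref{prop:cut} for the metric $r^{-2}g$ and the annulus between radii $1$ and $2$. Since $\E(M\setminus B_r)\to0$, \eqref{eq:cut} and Lemma \ref{lem:top} give
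\begin{equation}\label{eq:exhaust}
\bb(\partial Z_r)\le C\qquad\text{and}\qquad b_2(Z_r)\le b_2(M)+C\qquad\text{for large }r .
\end{equation}

(1) This is Theorem \ref{thm:local}(3) with $\eps=\frac12$, applied to the rescaled ball $B_{r/2}(x)$.

(2) If $r^{-4}\Vol B_r(p)\to0$, then $J(\partial Z_r)\to0$ by \eqref{eq:cut}. By \eqref{eq:cgb}, the integers $\chi(Z_r)$ converge to $\E(M)-\D(M)$, so they eventually equal it.

(3) We argue as in \cite{Ozu26}. Since $b_2(M)$ is finite, $H_2(Z_r)\to H_2(M)$ is onto for large $r$, and then $\tau(Z_r)=\tau(M)$. In the signature formula \cite[Theorem 4.14]{APS75}, the local boundary term \cite{DW07} is bounded by $CJ(\partial Z_r)\to0$. Hence, with $W^\pm$ the two halves of the Weyl tensor,
\[
\eta(\partial Z_r)+\tau(M)\longrightarrow\frac1{12\pi^2}\int_M\bigl(|W^+|^2-|W^-|^2\bigr).
\]
We conclude with $|W^+|^2+|W^-|^2\le|R|^2-\frac12|\Ric^\circ|^2$.
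\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:exotic}]
Let $M$ be homeomorphic to $\R^4$ and carry such a metric. It has finite energy by Theorem \ref{thm:main}. By \eqref{eq:exhaust}, which does not use the assumption on volume growth, $M$ is exhausted by compact smooth domains with bounded $b_2$. As observed in \cite{Ozu26}, its Taylor invariant is then finite by \cite[Theorem 4.2]{Tay97}. This invariant is infinite for uncountably many smooth structures on $\R^4$ \cite[Example 5.10]{Tay97}.
\end{proof}

\end{document}
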